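\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[2]{\smallbreak\noindent\emph{\underline{Step #1}. #2}\par\nobreak\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{\bf\Large Solutions with a Cantor set of energies for the superlinear Lane--Emden equation on smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
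We study the energy levels of the Dirichlet problem for
\[
-\Delta U=|U|^{q-2}U,\qquad 2<q<2^*,
\]
in any dimension $N\ge2$. When $q$ is not an even integer, we construct a smooth bounded domain with one solution for each sequence of zeroes and ones, whose energies form a Cantor set. We also construct a bounded open set, with finitely many components, for which the energies fill an interval. For even $q$ neither can happen. By contrast, the lowest level is isolated for every $q$, with no regularity of the set. This answers questions of Brasco and Franzina on the $q$-spectrum of the Laplacian. The construction combines a natural constraint with oscillating variations of the boundary.
\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification}. 35J61, 35P30, 58E05, 58K05}

\section{Introduction}

This paper is about the \emph{energy levels} of the solutions of
\begin{equation}\label{LE}
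-\Delta U=|U|^{q-2}U\quad\text{in }\Omega,\qquad U=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\RR^N$ is open, $N\ge2$, and $2<q<2^*$ (that is, $q(N-2)<2N$). The energy is
\[
\EE(U)=\frac12\int_\Omega|\nabla U|^2-\frac1q\int_\Omega|U|^q .
\]
As in \cite{BF2}, we call $\Omega$ \emph{admissible} if $\mathcal D^{1,2}_0(\Omega)$ embeds compactly in $L^q(\Omega)$. Every bounded open set is admissible.

Problem \eqref{LE} describes the separable solutions of the fast diffusion equation, and it can also be read as an eigenvalue problem. The critical values of the Dirichlet integral on the unit sphere of $L^q(\Omega)$ form the \emph{$q$-spectrum} $\Spec(\Omega;q)$. They are the numbers
\begin{equation}\label{lam}
\lambda=\|U\|_{L^q}^{q-2}=\Big(\frac{2q}{q-2}\,\EE(U)\Big)^{1-2/q},
\end{equation}
with $U$ a nontrivial solution of \eqref{LE}. The least of them, $\lambda_1(\Omega;q)$, is the best Poincar\'e--Sobolev constant, and Lusternik--Schnirelmann theory supplies a divergent sequence of others.

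For $q=2$ that sequence is the whole spectrum. For $1<q<2$, Brasco and Franzina \cite{BF1,BF2} showed on disconnected sets that the spectrum need not be discrete, that its first point need not be isolated, and that the variational sequence need not exhaust it. Their examples superpose solutions living on small components, whose energy is small. When $q>2$, a solution on a small component has large energy, and the mechanism is lost. Accordingly, three questions are left open for $2<q<2^*$ in \cite[Section 1.3]{BF2}: whether the spectrum is discrete, whether it consists of the Lusternik--Schnirelmann values, and whether $\lambda_1(\Omega;q)$ is isolated. We are not aware of later answers.

Our first result gives a negative answer to the first two, even for smooth connected sets. We state it here in short form; Section \ref{sec:main} has the details.

\begin{theorem}\label{th1}
Let $N\ge2$, and assume that $q\in(2,2^*)$ is not an even integer.
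\begin{itemize}
\item[(a)] There is a bounded connected open set $\Omega\subset\RR^N$ of class $C^\infty$ such that to each $\LL\in\{0,1\}^\NN$ there corresponds a solution $U_\LL$ of \eqref{LE} with two nodal domains, and $\LL\mapsto\EE(U_\LL)$ is continuous and injective. Thus $\Spec(\Omega;q)$ contains a Cantor set.
\item[(b)] For every integer $s$, there is a bounded open set $\Omega\subset\RR^N$ of class $C^s$, with finitely many components, such that $\Spec(\Omega;q)$ contains an interval of positive length.
\end{itemize}
\end{theorem}

Some related phenomena are known. The Morse--Sard theorem fails for certain smooth functionals on Hilbert space \cite{Ku}. Pol\'a\v{c}ik, Rybakowski and Simondon \cite{PR,PS} obtained very degenerate sets of equilibria for semilinear equations by designing a nonlinearity $f(x,U)$. For the homogeneous $p$-Laplacian, Bobkov \cite{Bo} has recently found eigenvalues outside the Lusternik--Schnirelmann sequence. In Theorem \ref{th1} the operator is the Laplacian, the nonlinearity is a fixed power, and only the domain is at our disposal.

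The plan of the proof resembles that of Barutello, Boscaggin and Verzini \cite{BBV}, who coded solutions of a weighted superlinear ODE by binary sequences. They start from multi-bump profiles in a singular limit, and confine the problem to a \emph{natural constraint} (see also \cite{NV}), on which the equation holds up to finitely many conditions. They then realize all finite words, with estimates that allow the length of the word to tend to infinity. In their setting each symbol $1$ occupies a bump of its own and costs a fixed amount of energy. On a bounded domain we have to store infinitely many symbols at a finite total cost. We therefore use just two bumps, of opposite signs, and record the successive symbols in the position of the nodal line between them, at finer and finer scales.

What makes this possible is the behavior at a point where the nodal line meets the boundary. There $|U|^q$ looks like $|xy|^q$, and the Fourier transform of $|x|^q$ decays only like a power, unless $q$ is even. So a boundary ripple of frequency $n$ changes the constrained energy by an oscillating term that is only polynomially smaller than the ripple itself. This is enough to split a very degenerate critical point into several, equally degenerate, with prescribed values.

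Both the restriction on $q$ and the change of sign are necessary. The next theorem shows this, and answers the third question.

\begin{theorem}\label{th2}
Let $N\ge2$, $2<q<2^*$, and let $\Omega\subset\RR^N$ be admissible.
\begin{itemize}
\item[(a)] The numbers \eqref{lam} with $U\ge0$ have no finite accumulation point, and $\lambda_1(\Omega;q)$ is isolated in $\Spec(\Omega;q)$.
\item[(b)] If $q$ is an even integer, $\Spec(\Omega;q)$ has no finite accumulation point.
\end{itemize}
\end{theorem}

In particular, \emph{the $q$-spectrum is discrete on all smooth bounded domains if and only if $q$ is an even integer}. Part (b) is an instance of the classical Morse--Sard theorem for analytic functionals \cite{FNSS}, and is included for completeness. On smooth domains, the analyticity behind part (a) has been exploited by Feireisl and Simondon \cite{FS} and by Dancer \cite{Da}. The new point in (a) is that no assumption on the boundary is made; for this we adapt a level set argument of Cranston and McConnell \cite{CM}. Some consequences and limitations of the results are collected in Remark \ref{rem:final}.

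\section{Main result and strategy of the proof}\label{sec:main}

We write $g(s)=|s|^{q-2}s$ and $\nu=2q+2$, and we fix $0<\alpha<\min\{1,q-2\}$. The notation $f_1\asymp f_2$ means that $f_1/f_2$ lies between two positive constants. We work on the cylinder
\[
\Cy=(\RR/2\pi\mathbb Z)\times(0,h),\qquad z=x+iy,\qquad d(y)=y(h-y),
\]
where $h>0$ is fixed once and for all by Lemma \ref{base}. Integrals and norms refer to $\Cy$ unless otherwise stated. The $C^j$ norm is the largest sup norm of a derivative of order at most $j$.

The map $\Phi_*(z)=e^{iz}$ sends $\Cy$ onto an annulus. By a \emph{pair} $(\Phi,\kappa)$ we mean a function $\Phi\in C^4(\Cb;\mathbb C)$, holomorphic in $\Cy$, and a number $\kappa\ge0$, such that
\[
[\Phi,\kappa]:=\|\Phi-\Phi_*\|_{C^4}+\kappa<\eps_1 .
\]
Here $\eps_1$ is so small that $\Phi$ embeds $\Cb$ and $X:=1+\kappa\re\Phi\ge1/2$. If $N=2$ we set $\Omega=\Phi(\Cy)$. If $N\ge3$ and $\kappa>0$ we set
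\[
\Omega=\big\{(w',w_N)\in\RR^{N-1}\times\RR:\ |w'|-\kappa^{-1}+iw_N\in\Phi(\Cy)\big\}.
\]
In both cases $\Omega$ is bounded, connected, and as regular as $\Phi$. To the pair we attach the coefficients $c=(a,b)$, where
\begin{equation}\label{ab}
a=X^{-(N-2)(q-2)/2}|\Phi'|^2,\qquad b=\tfrac14(N-2)(N-4)\,\kappa^2X^{-2}|\Phi'|^2,
\end{equation}
and the problem
\begin{equation}\label{cyl}
-\Delta v+bv=a\,g(v)\quad\text{in }\Cy,\qquad v=0\quad\text{on }\partial\Cy,
\end{equation}
with energy
\[
J_c(v)=\int\Big(\frac12|\nabla v|^2+\frac12bv^2-\frac1qa|v|^q\Big).
\]
If $v$ solves \eqref{cyl}, then $U=(X^{-(N-2)/2}v)\circ\Phi^{-1}$ solves \eqref{LE}; for $N\ge3$ it is regarded as a function of $|w'|-\kappa^{-1}+iw_N$. This follows by writing the Laplacian in cylindrical coordinates and using conformal invariance in the plane. Moreover, $\EE(U)=J_c(v)$ if $N=2$, and $\EE(U)=|S^{N-2}|\kappa^{2-N}J_c(v)$ if $N\ge3$.

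\begin{theorem}\label{thmain}
Let $q>2$ be different from an even integer, and let $s\ge4$ be an integer.
\begin{itemize}
\item[(a)] There are a pair with $\Phi\in C^\infty(\Cb)$ and $\kappa>0$, and positive numbers $E,\delta_1,\delta_2,\dots$ with $\delta_{k+1}\le\delta_k/3$, such that for every $\LL\in\{0,1\}^\NN$ problem \eqref{cyl} has a solution $v_\LL$ with two nodal domains and
\[
J_c(v_\LL)=E+\sum_{k\ge1}\LL_k\delta_k .
\]
\item[(b)] There are pairs $(\Phi^1,\kappa),\dots,(\Phi^D,\kappa)$, with $\Phi^i\in C^s(\Cb)$ and $\kappa>0$, and an interval of positive length, each point of which equals $\sum_iJ_{c^i}(v^i)$ for suitable solutions $v^i$ of the corresponding problems \eqref{cyl}.
\end{itemize}
\end{theorem}

We now describe the constraint. The pair $(\Phi_*,0)$ has coefficients $c_*=(e^{-2y},0)$. For these, Lemma \ref{base} provides a solution $u$ with one positive and one negative bump, which is nondegenerate up to translations in $x$. Fix $\zeta\in C_c^\infty((\pi/4,\pi/2)\times(0,h))$ with $\int\zeta u_x=-1$, and let
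\[
\mathcal N_c=\Big\{v\in H^1_0(\Cy):\ J_c'(v)\varphi=0\ \text{ whenever }\int\zeta\varphi=0\Big\}.
\]
We parametrize a piece of $\mathcal N_c$ by solving, for $v$ and $\mu\in\RR$,
\begin{equation}\label{constr}
-\Delta v+bv-a\,g(v)=\mu\zeta,\qquad v|_{\partial\Cy}=0,\qquad\int\zeta(v-u)=t .
\end{equation}

\begin{proposition}\label{propN}
There are $\eps_0,C>0$ such that, if $|t|<\eps_0$ and $\|c-c_*\|_{C^3}<\eps_0$, problem \eqref{constr} has a solution $(v_t,\mu_t)$, where $v_t$ has two nodal domains and $\|v_t\|_{C^{2,\alpha}}\le C$. Setting $F_c(t)=J_c(v_t)$, the following hold.
\begin{itemize}
\item[(i)] $F_c'(t)=\mu_t$. For each $j\ge1$, both $F_c(t)$ and $\mu_t$ are $C^j$ functions of $(t,c)\in\RR\times C^{j+2}$. The function $F_{c_*}$ is constant.
\item[(ii)] If also $\|\tilde c-c_*\|_{C^3}<\eps_0$, then
\[
\Big|F_{\tilde c}(t)-F_c(t)-\int\Big(\frac{\tilde b-b}2v_t^2-\frac{\tilde a-a}q|v_t|^q\Big)\Big|\le C\|\tilde c-c\|_{C^1}^2 .
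\]
\item[(iii)] If $c$ is smooth, $B\ge1$, and $\|c\|_{C^{j+1}}\le B^{j-1}$ for $2\le j\le\bar\jmath$, then $|F_c^{(j)}|\le C(\bar\jmath)B^j$ for $0\le j\le\bar\jmath$.
\item[(iv)] There are functions $\xi_k(t,y)$, $k=0,1$, with $|\xi_k-k\pi|+|\partial_y\xi_k|\le1/10$ and
\[
|v_t(x,y)|\asymp d(y)\min_k|x-\xi_k(t,y)|,
\]
uniformly in $t$ and $c$. If $c$ is smooth, then $\xi_k(t):=\xi_k(t,0)$ and $\omega_k(t):=|\partial_{xy}v_t(\xi_k(t),0)|$ satisfy
\[
\tfrac12\le\xi_k'\le2,\qquad\omega_k\ge1/C,\qquad|\xi_k''|+|\omega_k'|\le C .
\]
\end{itemize}
\end{proposition}

By (i) the constraint is natural: critical points of $F_c$ give solutions of \eqref{cyl}. We decrease $\eps_1$ so that the proposition applies to all pairs, and write $F_{\Phi,\kappa}$ for $F_c$. A point $t$ is called \emph{$m$-flat} if $F^{(j)}(t)=0$ for $1\le j\le m$. The passage from words of one length to words of the next is given by the following result.

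\begin{proposition}\label{split}
Assume that $q$ is not an even integer, and let $m\ge2\nu+3$ and $m'\ge1$ be integers. There is an integer $A=A(m,m')\ge6$ with the following property. Let $M\ge2$, and suppose that
\begin{itemize}
\item[(H1)] $\Phi\in C^\infty(\Cb)$, $[\Phi,\kappa]\le\eps_1/2$ and $\|\Phi\|_{C^A}\le M$;
\item[(H2)] $t_1,\dots,t_P\in[-\eps_0/2,\eps_0/2]$ are $m$-flat for $F_{\Phi,\kappa}$, and their mutual distances are at least $1/M$;
\item[(H3)] $K$ and $n$ are integers with $1\le K\le M$ and $n\ge M^A$.
\end{itemize}
Then there is a pair $(\tilde\Phi,\kappa)$ such that
\begin{equation}\label{size}
\|\tilde\Phi-\Phi\|_{C^j}\le n^{\nu-m+2j}\qquad\text{for every }j\ge0,
\end{equation}
and such that, for $1\le p\le P$ and $0\le r<K$,
\begin{equation}\label{children}
t_{p,r}=t_p+\frac{2\pi r}{Kn\,\xi_0'(t_p)}\quad\text{is $m'$-flat for }F_{\tilde\Phi,\kappa},\qquad
F_{\tilde\Phi,\kappa}(t_{p,r})=F_{\Phi,\kappa}(t_p)+\frac r{Kn^m}.
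\end{equation}
Here $\xi_0$ refers to $(\Phi,\kappa)$. Moreover, for any $\tilde\kappa\ge0$ close enough to $\kappa$, depending on all the data, one can choose $\tilde\Phi$ so that the same holds with $F_{\tilde\Phi,\tilde\kappa}$ in place of $F_{\tilde\Phi,\kappa}$.
\end{proposition}

The polynomial bound in (H3) is needed only for part (b) of Theorem \ref{thmain}. Section \ref{sec:tech} contains preliminary material, and Proposition \ref{propN} is proved in Section \ref{sec:N}. In Section \ref{sec:osc} we compute the effect of a ripple, and in Section \ref{sec:flat} we deduce Proposition \ref{split}. The limit procedure and the proof of Theorem \ref{th2} are in Section \ref{sec:end}.

\section{Some technical results}\label{sec:tech}

We use without further comment the maximum principle, Hopf's lemma, the Schauder estimates \cite{GT}, and unique continuation for Schr\"odinger operators with bounded potential.

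\subsection{A two-bump solution on a thin annulus}

\begin{lemma}\label{base}
If $h$ is small, problem \eqref{cyl} with $c=c_*$ has a solution $u\in C^{3,\alpha}(\Cb)$ such that:
\begin{itemize}
\item[(i)] $u\asymp d(y)\sin x$, $u_x>0$ for $|x|<\pi/2$, and $|u_x|\asymp d(y)$ for $|\sin x|\le1/2$;
\item[(ii)] the kernel of $L=-\Delta-e^{-2y}g'(u)$ in $H^1_0(\Cy)$ is spanned by $u_x$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{1}{Construction of $u$.}
Minimize $\int|\nabla v|^2/(\int e^{-2y}|v|^q)^{2/q}$ on $H^1_0((0,\pi)\times(0,h))$. By Steiner symmetrization there is a positive minimizer that is even about $x=\pi/2$ and nondecreasing in $x$ on $(0,\pi/2)$. Normalize it to solve the equation, and let $u$ be its odd extension to $\Cy$. Since $g\in C^{1,\alpha}_{\rm loc}$, we have $u\in C^{3,\alpha}(\Cb)$. Moreover $Lu_x=0$, and $u_x\ge0$ for $|x|<\pi/2$. The strong maximum principle and Hopf's lemma, applied to $u$ and $u_x$, give (i).

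\step{2}{The limit $h\to0$.}
Set $W_h(x,y)=h^{2/(q-2)}u(\pi/2+hx,hy)$ on $R_h=\{|x|<\pi/(2h),\ 0<y<1\}$, and extend it by zero to $S=\RR\times(0,1)$. The minimum of the rescaled quotient tends to the infimum of $\int_S|\nabla v|^2/\|v\|_{L^q(S)}^2$ on $H^1_0(S)$. So $W_h$ is bounded in $H^1_0(S)$, and by elliptic estimates in $L^\infty(S)$. By monotonicity,
\[
2|x|\,W_h(x,y)^2\le\int_\RR W_h(\cdot,y)^2\le\int_S|\partial_yW_h|^2\le C .
\]
Thus a subsequence converges in $L^q(S)$, and uniformly, to a positive minimizer $W$ of the limit quotient. It is even in $x$ and solves $-\Delta W=W^{q-1}$.

\step{3}{The operator $L_\infty=-\Delta-g'(W)$ has no nonzero kernel element $\varphi\in H^1_0(S)$ even in $x$.}
We follow the method of Lin \cite{Lin}; see also \cite{Da}. Suppose that $\varphi$ is such an element. Since $W\to0$ at infinity, $W$ and $\varphi$ decay exponentially, together with their derivatives up to order two. From $L_\infty W=(2-q)W^{q-1}$ we get $\int_SW^{q-1}\varphi=0$, so $\varphi$ changes sign.

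By minimality, the quadratic form of $L_\infty$ is nonnegative on the hyperplane $\{\int_SW^{q-1}v=0\}$. Any zero of the form in this hyperplane solves $L_\infty v=\beta W^{q-1}$, and testing with $W$ gives $\beta=0$. If $\varphi$ had three nodal domains, a nontrivial combination of its restrictions to two of them would be such a zero, against unique continuation. Hence $\{\varphi>0\}$ and $\{\varphi<0\}$ are connected.

For $y_0\in\{0,1\}$, the function $Z=xW_x+(y-y_0)W_y$ satisfies $L_\infty Z=2W^{q-1}$. Green's formula gives $\int_{\partial S}Z\,\partial_{\mathbf n}\varphi=0$, that is, $\int_\RR W_y\varphi_y\,dx=0$ on each of the two boundary lines. On each line $W_y$ has a strict sign, and $\varphi_y\not\equiv0$ by unique continuation. So $\varphi_y$ takes both signs on each line.

Changing the sign of $\varphi$ if necessary, we find $0<x_1<x_2$ such that $\varphi>0$ just below $(x_1,1)$ and $\varphi<0$ just below $(\pm x_2,1)$. An arc in $\{\varphi<0\}$ joining the two points $(\pm x_2,1)$ separates $(x_1,1)$ from the line $y=0$. But $\{\varphi>0\}$ is connected and reaches both, a contradiction.

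\step{4}{Proof of (ii).}
The operator $L$ commutes with the commuting reflections $x\mapsto-x$ and $x\mapsto\pi-x$. We may thus consider kernel elements with a definite parity under each. One that is odd about $\pi/2$ vanishes for $x=\pm\pi/2$. It is then a multiple of $u_x$, which is a positive Dirichlet eigenfunction on $\{|x|<\pi/2\}$.

Suppose that elements even about $\pi/2$ exist for a sequence $h\to0$. After rescaling we get functions $\varphi_h$ on $R_h$, even in $x$, of unit $L^2$ norm, with Dirichlet or Neumann conditions on the vertical sides. They satisfy
\[
\pi^2\le\int_{R_h}|\nabla\varphi_h|^2=\int_{R_h}e^{-2hy}g'(W_h)\varphi_h^2\le C .
\]
Since $W_h\le C|x|^{-1/2}$, a local weak limit of $\varphi_h$ is nonzero. This contradicts Step 3.
\end{proof}

\subsection{Estimates on arbitrary admissible sets}

The two lemmas below are used only for Theorem \ref{th2}. Let $\Omega$ be admissible. We recall from \cite[Section 2]{BF2} that $\mathcal D^{1,2}_0(\Omega)=H^1_0(\Omega)$ embeds compactly in $L^2(\Omega)$, and that solutions of \eqref{LE} are bounded in $L^\infty$ in terms of $N$, $q$ and their $L^q$ norm. Let $G=(-\Delta)^{-1}$, with Dirichlet conditions. Since the first eigenvalue of the Laplacian is positive, the torsion function is bounded \cite{BC}. Thus there is $T$ such that $\|Gf\|_\infty\le T\|f\|_\infty$ for $f\in L^2\cap L^\infty$.

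\begin{lemma}\label{dom}
Let $W\in H^1_0(\Omega)\cap L^\infty(\Omega)$ be nonnegative and superharmonic, and let $\delta>0$.
\begin{itemize}
\item[(i)] If $f\in L^2\cap L^\infty$ vanishes on $\{W\le\delta\}$, then $|Gf|\le\delta^{-1}\|Gf\|_\infty W$.
\item[(ii)] $G(W^{q-1}1_{\{W\le\delta\}})\le C\delta^{q-2}W$, with $C=C(q,T)$.
\item[(iii)] If $w_j\in H^1_0(\Omega)$, $\|\Delta w_j\|_\infty$ is bounded, and $w_j\to0$ in $L^2$, then $w_j\to0$ uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\varphi=(\pm Gf-\delta^{-1}\|Gf\|_\infty W)^+$ vanishes on $\{W>\delta\}$. Hence $\int_\Omega|\nabla\varphi|^2\le\pm\int_\Omega f\varphi=0$, which proves (i).

For (ii), let $f_l$ be the restriction of $W^{q-1}$ to $\{2^{-l-1}\delta<W\le2^{-l}\delta\}$. By (i), $Gf_l\le2T(2^{-l}\delta)^{q-2}W$, and we sum over $l\ge0$.

For (iii), the extension of $|w_j|$ by zero satisfies $-\Delta|w_j|\le C$ in $\RR^N$. The mean value inequality gives $\|w_j\|_\infty\le C\rho^{-N/2}\|w_j\|_{L^2}+C\rho^2$ for every $\rho>0$.
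\end{proof}

\begin{lemma}\label{analytic}
Let $\mathcal Z$ be a real analytic map from a neighborhood of $0$ in a Banach space into that space, with $\mathcal Z(0)=0$ and $\mathcal Z'(0)$ Fredholm. Let $e$ be a real analytic function that is constant along each analytic arc of zeros of $\mathcal Z$. Then $e=e(0)$ at all zeros of $\mathcal Z$ close to $0$.
\end{lemma}

\begin{proof}
The analytic Lyapunov--Schmidt reduction makes the problem finite dimensional. If the conclusion failed, $0$ would lie in the closure of the semianalytic set $\{\mathcal Z=0,\ e\ne e(0)\}$. By the curve selection lemma \cite{Lo}, $0$ would be the endpoint of an analytic arc otherwise contained in that set. This is excluded by assumption.
\end{proof}

\section{Some properties of $\mathcal N_c$ and proof of Proposition \ref{propN}}\label{sec:N}

The function $g$ has only finitely many derivatives at $0$, whereas we need $F_c$ to be smooth. We therefore straighten the nodal lines, in the spirit of the partial hodograph transform \cite{KN}.

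\step{1}{A chart that freezes the nodal set.}
Let $\mathcal X=\{\psi\in C^{2,\alpha}(\Cb):\psi|_{\partial\Cy}=0\}$ and $\mathcal Y=C^{0,\alpha}(\Cb)$. Division by $d$ is bounded from the $C^{j+1,\alpha}$ functions vanishing on $\partial\Cy$ to $C^{j,\alpha}$. By the Leibniz rule, it maps $\mathcal X$ boundedly into
\[
\mathcal A=\{\gamma\in C^{1,\alpha}(\Cb)\cap C^2(\Cy):\ d\,\nabla^2\gamma\in\mathcal Y\}.
\]
This space is closed under products and under composition with smooth functions. Choose a smooth $\eta(x)$, equal to $1$ for $|\sin x|\le1/4$ and to $0$ for $|\sin x|\ge1/2$. Since $u,u_x\in\mathcal X$, Lemma \ref{base} (i) shows that
\[
\gamma=\frac{\eta\psi}{u_x},\qquad\beta=\frac{(1-\eta)\psi}u
\]
define bounded linear maps $\mathcal X\to\mathcal A$. For $\psi$ in a small ball of $\mathcal X$ we put
\[
\chi(x,y)=(x-\gamma(x,y),y),\qquad V=u(1+\beta)=u+(1-\eta)\psi,\qquad v=V\circ\chi^{-1}.
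\]
Then $\chi$ is a $C^1$ diffeomorphism of $\Cb$. The derivatives $\partial_x,\partial_y$ of $v$ correspond to the derivatives
\[
D_1=(1-\gamma_x)^{-1}\partial_x,\qquad D_2=\partial_y+\gamma_yD_1
\]
of $V$. In $D_iD_jV$ the second derivatives of $\gamma$ occur only in products
\[
V_x\nabla^2\gamma=(V_x/d)\,(d\,\nabla^2\gamma)\in\mathcal Y .
\]
Consequently $\psi\mapsto D_iD_jV$ is smooth with values in $\mathcal Y$, and $v$ is bounded in $C^{2,\alpha}$. The same smoothness holds for $g(V)=g(u)(1+\beta)^{q-1}$. Therefore
\[
\mathcal G(\psi,c)=-D_1^2V-D_2^2V+(b\circ\chi)V-(a\circ\chi)g(V)=\big(-\Delta v+bv-a\,g(v)\big)\circ\chi
\]
is a $C^j$ map of $(\psi,c)\in\mathcal X\times C^{j+2}$ into $\mathcal Y$, for every $j\ge1$. Differentiating $a\circ\chi$ and $b\circ\chi$ in $\psi$ differentiates $a$ and $b$ in $x$, so that
\begin{equation}\label{DG}
\|D_\psi^j\mathcal G\|\le C_j(1+\|c\|_{C^{j+1}}),\qquad\|D_c\mathcal G[\dot c]\|_{\mathcal Y}\le C\|\dot c\|_{C^1}.
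\end{equation}

\step{2}{Solution of \eqref{constr}.}
We have $\mathcal G(0,c_*)=0$. Using $u_x\gamma+u\beta=\psi$ and $Lu_x=0$, we find
\[
D_\psi\mathcal G(0,c_*)\psi=-\Delta\psi+\gamma\Delta u_x-e^{-2y}g'(u)u\beta=L\psi .
\]
On the support of $\zeta$ we have $\chi=\mathrm{id}$ and $v=u+\psi$. So \eqref{constr} becomes
\begin{equation}\label{sys}
\mathcal G(\psi,c)=\mu\zeta,\qquad\int\zeta\psi=t .
\end{equation}
The linearization $(\psi,\mu)\mapsto(L\psi-\mu\zeta,\int\zeta\psi)$ is Fredholm of index zero. It is also injective: testing $L\psi=\mu\zeta$ with $u_x$ gives $\mu=0$, so $\psi$ is a multiple of $u_x$, and $\int\zeta\psi=0$ forces $\psi=0$.

The implicit function theorem now gives a solution $(\psi_t,\mu_t)$ of \eqref{sys} for $(t,c)$ near $(0,c_*)$ in $\RR\times C^3$, along which the linearization has a uniformly bounded inverse. This solution is a $C^j$ function of $(t,c)\in\RR\times C^{j+2}$. By \eqref{DG} it is Lipschitz in $c$ for the $C^1$ norm. The corresponding $v_t$ has two nodal domains, because $V$ has the sign of $u$.

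\step{3}{Proof of (i) and (ii).}
The function $v$ depends on $\psi$ continuously in $C^2$, and in a $C^1$ way in $C^0$. Write the increment of the Dirichlet integral between $v$ and $\hat v$ as $-\int\Delta(v+\hat v)(\hat v-v)$. Then, along any $C^1$ curve of parameters $(t,c)$, the derivative of $F_c(t)$ is
\[
\mu\,\dot t+\int\Big(\frac{\dot b}2v^2-\frac{\dot a}q|v|^q\Big).
\]
This gives $F_c'=\mu$ and the regularity of $F_c$. Integrating along the segment from $c$ to $\tilde c$, and using the Lipschitz dependence of $v$, we obtain (ii). If $c=c_*$, the coefficients do not depend on $x$, and testing \eqref{constr} with $\partial_xv_t$ gives $\mu_t\int\zeta\,\partial_xv_t=0$. The integral is close to $-1$, so $\mu_t=0$.

\step{4}{Proof of (iii) and (iv).}
We claim that $\|\partial_t^j(\psi_t,\mu_t)\|\le C(\bar\jmath)B^{j-1}$ for $1\le j\le\bar\jmath$. For $j=1$ this is the bound on the inverse. For $j\ge2$, differentiate \eqref{sys} $j$ times. The linearization applied to $\partial_t^j(\psi_t,\mu_t)$ is a sum of terms
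\[
D_\psi^i\mathcal G\,[\partial_t^{j_1}\psi_t,\dots,\partial_t^{j_i}\psi_t],\qquad i\ge2,\quad j_1+\dots+j_i=j .
\]
By \eqref{DG} and induction, each is at most $CB^{i-1}B^{j-i}$. The claim follows, and with it (iii). The first two derivatives are bounded uniformly, since they involve only $\|c\|_{C^3}$.

Finally, set $\xi_k(t,y)=k\pi-\gamma(k\pi,y)$. The estimate on $|v_t|$ follows from $V\asymp d(y)\sin x$. Also $\omega_k=|D_1D_2V(k\pi,0)|$, which is close to $|u_{xy}(k\pi,0)|>0$. At $(t,c)=(0,c_*)$ we have $\partial_t\psi=-u_x$, and hence $\xi_k'=1$. Decreasing $\eps_0$, we get (iv). \qed

\section{The effect of an oscillating variation}\label{sec:osc}

In view of Proposition \ref{propN} (ii), we need the integrals of $|v_t|^q$ and $v_t^2$ against $e^{inz}$. The next lemma is where the arithmetic of $q$ enters. Put
\[
\theta=\alpha/2,\qquad c_q=-2\,\Gamma(q+1)^2\sin(\pi q/2),
\]
and note that $c_q=0$ exactly when $q$ is an even integer.

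\begin{lemma}\label{osc}
There are an integer $j_0$ and a constant $C$ such that the following holds. Let $t,c$ be as in Proposition \ref{propN}, with $c$ smooth, let $n\ge\|c\|_{C^{j_0}}$ be a positive integer, and let $f\in C^\infty(\Cb;\mathbb C)$. Then
\begin{gather}
\Big|\int e^{inz}f|v_t|^q-c_q\,n^{-\nu}\sum_{k=0,1}e^{in\xi_k(t)}f(\xi_k(t),0)\,\omega_k(t)^q\Big|\le C\|f\|_{C^{j_0}}n^{-\nu-\theta},\label{osc1}\\
\Big|\int e^{inz}f\,v_t^2\Big|\le C\|f\|_{C^{j_0}}n^{-\nu-\theta}.\label{osc2}
\end{gather}
\end{lemma}

\begin{proof}
We drop $t$, and assume that $\|f\|_{C^{j_0}}\le1$ and that $n$ is large. Define $\epsilon\in(0,1/2)$ by $(1-\epsilon)(\nu+\alpha)=\nu+\theta$, and set
\[
\rho=n^{\epsilon-1},\qquad\text{so that}\quad\rho^{\nu+\alpha}=n^{-\nu-\theta},\qquad\rho^2\|c\|_{C^{j_0}}\le n^{2\epsilon-1}\le1 .
\]
Choose an integer $j_1$ with $\epsilon j_1\ge\nu+1$, and let $j_0=j_1+2$.

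We call a term \emph{negligible} if it is $O(n^{-\nu-\theta})$. The region $y>\rho$ gives a negligible contribution, since $|e^{inz}|\le e^{-n^\epsilon}$ there. Next, if a periodic function of $x$ has $j_1$-th derivative $O(\rho^{-j_1})$, its integral against $e^{inx}$ is $O((n\rho)^{-j_1})$, and hence negligible. Let $\vartheta$ be an even smooth cut-off, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\vartheta_k=\vartheta((x-\xi_k)/\rho)$.

\step{1}{The part carrying the factor $1-\vartheta_0-\vartheta_1$ is negligible.}
Take $x_*$ with $r=\min_k|x_*-\xi_k|\ge\rho$, and define
\[
w(x,y)=\frac{v(x_*+\rho x,\rho y)}{r\rho},\qquad|x|<\tfrac12,\quad0<y<2 .
\]
By Proposition \ref{propN} (iv), $|w|\asymp y$. As $\zeta$ vanishes near $\partial\Cy$, we have $-\Delta w=\hat a\,g(w)-\hat bw$, with $\hat a$ and $\hat b$ bounded in $C^{j_0}$.

We show by induction that $w_j=\partial_x^jw$ is bounded in $C^{2,\alpha}$ for $j\le j_1$, on rectangles that shrink slightly at each step. For $j=0$ this is the Schauder estimate. Suppose it holds up to order $j$. All the $w_i$ vanish on $y=0$, so the quotients $w_i/w$, $i\le j$, are bounded in $C^{1,\alpha}$. Now $\partial_x^ig(w)$ is $g(w)$ times a polynomial in these quotients. Thus $\Delta w_j$ is bounded in $C^{1,\alpha}$, and $w_j$ is bounded in $C^{3,\alpha}$, which completes the induction.

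Likewise, $\partial_x^j|w|^q$ is $|w|^q$ times a polynomial in the same quotients. Scaling back,
\[
|\partial_x^j|v|^q|+|\partial_x^j(v^2)|\le C\rho^{-j}\qquad\text{at }(x_*,y),\quad0<y<\rho,\quad j\le j_1,
\]
and the assertion follows for both integrals.

\step{2}{Proof of \eqref{osc1}.}
Translate $\xi_k$ to $0$, which produces the factor $e^{in\xi_k}$. At the origin $v$, $v_x$ and $v_{xx}$ vanish by the boundary condition, $v_y$ vanishes by Proposition \ref{propN} (iv), and $v_{yy}$ vanishes by the equation. Hence, for $|x|<2\rho$ and $0<y<\rho$,
\[
|v|=\omega_k|xy|+O(\rho^{2+\alpha}),\qquad f|v|^q=f(0,0)\,\omega_k^q|x|^qy^q+O(\rho^{2q+\alpha}).
\]
The integral of the last error is $O(\rho^{\nu+\alpha})$. Up to negligible terms, we also have
\[
\int_0^\rho e^{-ny}y^q\,dy=\frac{\Gamma(q+1)}{n^{q+1}},\qquad
\int_\RR\vartheta(x/\rho)|x|^qe^{inx}\,dx=-\frac{2\Gamma(q+1)\sin(\pi q/2)}{n^{q+1}} .
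\]
For the second formula, let $\delta\downarrow0$ in $\int_0^\infty x^qe^{(in-\delta)x}dx=\Gamma(q+1)(\delta-in)^{-q-1}$, and integrate by parts $j_1$ times in the portion containing $1-\vartheta(x/\rho)$. The product of the two expressions is $c_qn^{-\nu}$.

\step{3}{Proof of \eqref{osc2}.}
With the same origin, let $H$ solve $-\Delta H+bH=0$ in $(-3\rho,3\rho)\times(0,3\rho)$, with $H=v$ on the boundary of this rectangle. There $|v|\le C\rho^2$ and $|g(v)|\le C\rho^{2q-2}$. The maximum principle applies, because $\rho$ is small, and gives $|v-H|\le C\rho^{2q}$. Replacing $v^2$ with $H^2$ therefore changes the integral by $O(\rho^{2q+4})$, which is negligible.

Since $H=0$ on $y=0$, the Schauder estimates give $|\partial_x^jH|\le C\rho^{2-j}$ for $|x|<2\rho$, $y<\rho$ and $j\le j_1$. So the integral of $e^{inz}\vartheta_kfH^2$ over $\{y<\rho\}$ is negligible too.
\end{proof}

\section{Construction of new flat points}\label{sec:flat}

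Here we prove Proposition \ref{split}. Fix an integer $\bar\jmath>m+m'$ such that
\begin{equation}\label{jbar}
\theta\Big(1-\frac{m'}{\bar\jmath}\Big)-\frac{mm'}{\bar\jmath}\ge\frac\theta2 .
\end{equation}
Only derivatives of $\Phi$ of order at most $\max\{\bar\jmath,j_0\}+2$ will be used, and $A$ is taken at least this large.

We write $f_1\lesssim f_2$ if $|f_1|\le M^Cf_2$, where $C$ depends only on $N,q,m,m'$. The number $A$ is chosen last, and $n\ge M^A\ge2^A$. Hence any quantity that is $\lesssim n^{-\delta}$, with $\delta>0$ fixed, can be assumed as small as needed.

Put $F=F_{\Phi,\kappa}$. The coefficients $c$ and their derivatives of the relevant orders are $\lesssim1$. So Proposition \ref{propN} (iii) gives $F^{(m+1)}\lesssim1$, and by (H2)
\begin{equation}\label{oldflat}
F(t)-F(t_p)\lesssim n^{-m-1}\qquad\text{for }|t-t_p|\le4\pi/n .
\end{equation}

\step{1}{Two interpolation problems.}
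The $2P$ points $\xi_k(t_p)$ of the circle $y=0$ have mutual distances at least $1/(2M)$, so that $P\lesssim1$. To each such point $\xi$ associate the function $\big((1+e^{i(z-\xi)})/2\big)^\ell$. It equals $1$ at $\xi$, and has modulus at most $\exp(-\ell/(32M^2))$ at the other points. For a suitable integer $\ell\lesssim1$, the matrix of these values is within $1/2$ of the identity in the $\ell^\infty$ operator norm. Inverting it, we find polynomials $Q_p$ in $e^{iz}$, with degrees and coefficients $\lesssim1$, such that
\begin{equation}\label{Q}
Q_p(\xi_0(t_p))=1,\qquad Q_p=0\ \text{ at the other $2P-1$ points}.
\end{equation}

Next let $\tau_r=2\pi r/K$. Given real numbers $\sigma=(\sigma_{r,j})$, with $0\le r<K$ and $0\le j\le m'$, we look for
\begin{equation}\label{T}
T_\sigma(\tau)=\sum_{l=1}^{K(m'+1)}s_l(\sigma)e^{il\tau}\qquad\text{such that}\qquad T_\sigma^{(j)}(\tau_r)=\sigma_{r,j}.
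\end{equation}
A discrete Fourier transform in $r$ splits these conditions into $K$ Vandermonde systems of size $m'+1$, one for each class of $l$ modulo $K$. Their nodes are distinct integers $\lesssim1$, so their determinants have modulus at least $1$. By Cramer's rule, $s_l(\sigma)$ exists, is linear in $\sigma$, and satisfies $s_l(\sigma)\lesssim\max|\sigma_{r,j}|$.

\step{2}{Definition of the variation.}
Set
\[
Z_k(t)=-\frac{2c_q}q\,\frac{a}{\Phi'}(\xi_k(t),0)\,\omega_k(t)^q .
\]
Since $c_q\ne0$, we have $|Z_k|\asymp1$; moreover $|Z_k'|\le C$. Let $\mathcal Q$ be the cube of all $\sigma=(\sigma^1,\dots,\sigma^P)$ within distance $1$, in the max norm, of the point $\bar\sigma$ given by
\[
\bar\sigma^p_{r,0}=r/K,\qquad\bar\sigma^p_{r,j}=0\quad(1\le j\le m').
\]
For $\sigma\in\mathcal Q$ we define $\tilde\Phi=\Phi+\Psi$, where
\[
\Psi(z)=n^{\nu-m}\sum_{p,l}\frac{l^\nu s_l(\sigma^p)}{Z_0(t_p)}\,Q_p(z)\,\frac{e^{iln(z-\xi_0(t_p))}}{iln}.
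\]
This is a polynomial in $e^{iz}$ of degree $\lesssim n$, and the sum of the moduli of its coefficients is $\lesssim n^{\nu-m-1}$. As $|e^{iz}|\le1$ on $\Cb$, estimate \eqref{size} follows. In particular $\|\Psi\|_{C^4}\le1/n$, since $m\ge2\nu+3\ge\nu+9$. Thus $(\tilde\Phi,\kappa)$ is a pair.

Let $\tilde c$ be its coefficients, and let $\tilde F=F_{\tilde\Phi,\kappa}$. The chain rule gives
\begin{equation}\label{dc}
\|\tilde c-c\|_{C^j}\lesssim n^{\nu-m+j}\qquad(j\le\bar\jmath+1).
\end{equation}
So Proposition \ref{propN} (iii) applies to $\tilde c$ with some $B\lesssim n$, and
\begin{equation}\label{crude}
\tilde F^{(j)}\lesssim n^j\qquad(j\le\bar\jmath).
\end{equation}

\step{3}{Expansion of $\tilde F$.}
By \eqref{dc}, the error in Proposition \ref{propN} (ii) is $\lesssim n^{2(\nu-m+1)}\le n^{-m-1}$. From \eqref{ab}, up to errors bounded by $C\|\Psi\|_{C^1}^2\lesssim n^{-m-1}$,
\[
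\tilde a-a=\re\Big(\frac{2a}{\Phi'}\Psi'+a_1\Psi\Big),\qquad\tilde b-b=\re\Big(\frac{2b}{\Phi'}\Psi'+b_1\Psi\Big),
\]
where $a_1$ and $b_1$ are bounded constant multiples of $a/X$ and $b/X$.

We apply Lemma \ref{osc} to each term, with frequency $ln$. By \eqref{osc2}, the contribution of $\tilde b-b$ is $\lesssim n^{-m-\theta}$. In $\tilde a-a$, the terms in which the exponential is not differentiated carry an extra factor $1/n$, and contribute $\lesssim n^{-m-1}$. The remaining ones give
\[
n^m\big(\tilde F(t)-F(t)\big)-\re\sum_{p,l,k}s_l(\sigma^p)\frac{Z_k(t)}{Z_0(t_p)}\,Q_p(\xi_k(t))\,e^{iln(\xi_k(t)-\xi_0(t_p))}\lesssim n^{-\theta}.
\]

Now fix $p$, and consider, for $\tau\in[0,2\pi]$,
\[
t=t_p+\frac\tau{n\xi_0'(t_p)},\qquad f_p(\tau)=n^m\big(\tilde F(t)-F(t_p)\big).
\]
By \eqref{Q}, only the terms with this $p$ and with $k=0$ survive in the sum, up to an error $\lesssim1/n$. Also $n(\xi_0(t)-\xi_0(t_p))=\tau+O(1/n)$. Together with \eqref{oldflat}, this yields
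\[
\|f_p-\re T_{\sigma^p}\|_{C^0[0,2\pi]}\lesssim n^{-\theta}.
\]
By \eqref{crude}, the same difference is $\lesssim n^m$ in $C^{\bar\jmath}[0,2\pi]$. The interpolation inequality
\[
\|f\|_{C^{m'}}\le C\|f\|_{C^0}^{1-m'/\bar\jmath}\|f\|_{C^{\bar\jmath}}^{m'/\bar\jmath}
\]
and \eqref{jbar} then give, uniformly for $\sigma\in\mathcal Q$,
\begin{equation}\label{close}
\|f_p-\re T_{\sigma^p}\|_{C^{m'}[0,2\pi]}\lesssim n^{-\theta/2}.
\end{equation}

\step{4}{Choice of $\sigma$.}
The map $\Theta(\sigma)=\big(f_p^{(j)}(\tau_r)\big)_{p,r,j}$ is continuous on $\mathcal Q$, by Proposition \ref{propN} (i). By \eqref{T} and \eqref{close}, if $A$ is large then $|\Theta(\sigma)-\sigma|\le1/2$ in the max norm. Brouwer's theorem, applied to $\sigma\mapsto\bar\sigma+\sigma-\Theta(\sigma)$, gives $\sigma\in\mathcal Q$ with $\Theta(\sigma)=\bar\sigma$. This is exactly \eqref{children}.

If $\tilde F$ is replaced with $F_{\tilde\Phi,\tilde\kappa}$, and $\tilde\kappa$ is close to $\kappa$, then $\Theta$ changes by less than $1/2$ on the compact set $\mathcal Q$. The same argument then applies. \qed

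\section{Conclusion of the proofs}\label{sec:end}

We first prove Theorem \ref{thmain}, by iterating Proposition \ref{split}.

\step{1}{The initial pair.}
Let $m_1\ge2\nu+3$ be an integer. Since $F_{\Phi_*,0}$ is constant, we may apply Proposition \ref{split} to $(\Phi_*,0)$, with $P=K=1$, $t_1=0$, $m=m'=m_1$, and $M,n$ large. Using its last assertion, we obtain a pair $(\Phi_1,\kappa)$ with $\Phi_1$ smooth, $\kappa>0$ and $[\Phi_1,\kappa]<\eps_1/4$. For this pair, $0$ is $m_1$-flat, with value $E=J_{c_*}(u)>0$.

\step{2}{Finite words and the limit.}
Let $m_1\le m_2\le\cdots$ be integers, and put $A_k=A(m_k,m_{k+1})$. Suppose that the integers $K_k\ge2$ and $1=n_0<n_1<n_2<\cdots$ satisfy
\begin{equation}\label{growth}
\sum_{k\ge1}\frac1{n_k}<\min\Big\{\frac{\eps_1}4,\frac{\eps_0}{8\pi}\Big\},\qquad
M_k:=n_k^{1/A_k}\ge\max\big\{K_k,\ \|\Phi_1\|_{C^{A_k}}+n_{k-1}^{2A_k}\big\}.
\end{equation}
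We construct inductively maps $\Phi_{k+1}$, and points $t_w$ indexed by the words $w=(w_1,\dots,w_k)$ with $0\le w_i<K_i$. The points have mutual distances at least $n_k^{-2}$, are $m_{k+1}$-flat for $F_{\Phi_{k+1},\kappa}$, and satisfy
\begin{equation}\label{words}
F_{\Phi_{k+1},\kappa}(t_w)=E+\sum_{i=1}^k\frac{w_i}{K_in_i^{m_i}}.
\end{equation}
The case $k=0$ is Step 1. To pass from $k-1$ to $k$, apply Proposition \ref{split} to $(\Phi_k,\kappa)$, with data $m_k,m_{k+1},M_k,K_k,n_k$.

Let us check its hypotheses. By \eqref{size} and \eqref{children}, the $i$-th step changes the map by at most $1/n_i$ in $C^4$, and by at most $n_i^{2A_k-1}$ in $C^{A_k}$. It moves the points by at most $4\pi/n_i$. Hence (H1)--(H3) follow from \eqref{growth}. As for the new distances, points with the same parent are at least $\pi/(K_kn_k)\ge n_k^{-2}$ apart. The others are at least $1/M_k-4\pi/n_k\ge n_k^{-2}$ apart, because $n_k\ge M_k^6\ge32M_k$.

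By \eqref{size}, $\Phi_k$ converges to a map $\Phi$ in $C^j(\Cb)$, for every $j$ such that $2j\le m_k-\nu-1$ eventually. This includes $j=4$, and $(\Phi,\kappa)$ is a pair. Given an infinite sequence $\LL$ with $0\le\LL_k<K_k$, the points attached to its initial words converge to some $t_\LL$, which depends continuously on $\LL$. Proposition \ref{propN} (i) and \eqref{words} give
\begin{equation}\label{limit}
F_{\Phi,\kappa}'(t_\LL)=0,\qquad F_{\Phi,\kappa}(t_\LL)=E+\sum_{k\ge1}\frac{\LL_k}{K_kn_k^{m_k}}.
\end{equation}
Since the constraint is natural, $v_\LL=v_{t_\LL}$ solves \eqref{cyl}.

\step{3}{Proof of (a).}
Take $m_k=m_1+k-1$ and $K_k=2$, and let $n_k$ grow fast enough for \eqref{growth}. Then $\Phi\in C^\infty(\Cb)$, and \eqref{limit} is the required formula, with $\delta_k=1/(2n_k^{m_k})$.

\step{4}{Proof of (b).}
We distribute the digits of a number among several domains. This is the device by which sums of Cantor sets give counterexamples to Sard's theorem \cite{Gr}.

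Fix an integer $m\ge\max\{2\nu+3,\,2s+\nu+1\}$, take $m_k=m$ for all $k$, and let $A=A(m,m)$. Starting from a large integer $e_1\ge mA$, define
\[
e_{j+1}=e_j+\Big\lfloor\frac{e_j}{mA}\Big\rfloor,\qquad\hat n_j=2^{e_j},\qquad\hat K_j=\Big(\frac{\hat n_{j+1}}{\hat n_j}\Big)^m .
\]
Then $\hat K_j$ is an integer with $2\le\hat K_j\le\hat n_j^{1/A}$, and $e_{j+1}\ge(1+\frac1{2mA})e_j$. Choose $D$ with $(1+\frac1{2mA})^D\ge3A^2$, so that $\hat n_{j+D}^{1/A}\ge\hat n_j^{3A}$.

If $e_1$ is large, then for each $i=1,\dots,D$ the subsequences of $\hat n_j$ and $\hat K_j$ with $j\equiv i\pmod D$ satisfy \eqref{growth}. Step 2 yields a map $\Phi^i\in C^s(\Cb)$ for each $i$. By \eqref{limit}, the sums of the energies of solutions, one for each $i$, include all the numbers
\[
DE+\sum_{j\ge1}\frac{\LL_j}{\hat n_{j+1}^{\,m}},\qquad0\le\LL_j<\hat K_j .
\]
These are expansions in a mixed base, and they fill $[DE,DE+\hat n_1^{-m}]$. This proves Theorem \ref{thmain}.

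\medbreak
Theorem \ref{th1} follows from the correspondence of Section \ref{sec:main} and from \eqref{lam}. In (a), injectivity is ensured by $\delta_{k+1}\le\delta_k/3$. In (b), we take for $\Omega$ a union of translates of the $D$ domains, with disjoint closures; the energy is additive over them.

\medbreak
We turn to Theorem \ref{th2}. By admissibility, a sequence of solutions with bounded energy has a subsequence that converges in $H^1_0(\Omega)$ to a solution. So it is enough to consider solutions $U_j\to U$, and to prove that $\EE(U_j)=\EE(U)$ for large $j$.

If $q$ is even, we apply Lemma \ref{analytic} in $H^1_0(\Omega)$ to
\[
\mathcal Z(f)=U+f-G\big((U+f)^{q-1}\big),\qquad e(f)=\EE(U+f).
\]
These maps are polynomial, $\mathcal Z'(0)$ is a compact perturbation of the identity, and $\mathcal Z$ is the gradient of $e$. This proves (b). For (a), let $U_j,U\ge0$.

\step{1}{We have $U_j=U(1+f_j)$, with $\|f_j\|_\infty\to0$.}
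The $U_j$ are uniformly bounded, so $w_j=U_j-U\to0$ uniformly, by Lemma \ref{dom} (iii). Let $W=U+U_j$, and let $\beta_j\le1$ be the least constant with $|w_j|\le\beta_jW$. The equations give $|w_j|\le(q-1)G(W^{q-2}|w_j|)$. We split the argument of $G$ at the level $W=\delta$ and use Lemma \ref{dom} (ii), both at this level and at the level $\|W\|_\infty$. This gives
\[
|w_j|\le C\big(\delta^{q-2}\beta_j+\delta^{-1}\|w_j\|_\infty\big)W,
\]
with $C$ independent of $j$ and $\delta$. Fixing $\delta$ with $C\delta^{q-2}\le1/2$, we get $\beta_j\to0$. Finally, $|w_j|\le2\beta_j(1-\beta_j)^{-1}U$.

\step{2}{The operator $\mathcal Kf=U^{-1}G(U^{q-1}f)$ is compact on $L^\infty(\{U>0\})$.}
By Lemma \ref{dom} (ii), $\mathcal K$ is the limit in norm, as $\delta\to0$, of the operators
\[
\mathcal K_\delta f=U^{-1}G(U^{q-1}1_{\{U>\delta\}}f).
\]
For $f$ in a bounded set, the functions $U\mathcal K_\delta f$ are bounded in $H^1_0(\Omega)$ and have bounded Laplacians. They are thus relatively compact in $L^2$, and in $L^\infty$ by Lemma \ref{dom} (iii). Applying Lemma \ref{dom} (i) to their differences shows that $\mathcal K_\delta$ is compact.

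\step{3}{Conclusion.}
On the open unit ball of $L^\infty(\{U>0\})$, the maps
\[
\mathcal Z(f)=1+f-\mathcal K\big((1+f)^{q-1}\big),\qquad e(f)=\Big(\frac12-\frac1q\Big)\int_\Omega U^q(1+f)^q
\]
are analytic, and $\mathcal Z'(0)$ is Fredholm by Step 2. We have $\mathcal Z(f)=0$ exactly when $U(1+f)$ solves \eqref{LE}, and then $e(f)$ is its energy. Along an analytic arc of zeros, $U(1+f)=G(U^{q-1}(1+f)^{q-1})$ is a $C^1$ curve of critical points of $\EE$ in $H^1_0(\Omega)$, so $e$ is constant. Lemma \ref{analytic} and Step 1 give $\EE(U_j)=\EE(U)$ for large $j$.

It remains to consider solutions that change sign. Testing \eqref{LE} with $U^\pm$ gives $\|U^\pm\|_{L^q}^{q-2}\ge\lambda_1(\Omega;q)$. The corresponding eigenvalue is therefore at least $2^{1-2/q}\lambda_1(\Omega;q)$, and $\lambda_1(\Omega;q)$ is isolated in the whole spectrum. \qed

\begin{remark}\label{rem:final}
We end with two consequences of the construction and with what it leaves open.

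\textbf{Critical and supercritical exponents.} Theorem \ref{thmain} concerns a planar problem, and its proof never uses $q<2^*$. So, in every dimension, the statements about energies in Theorem \ref{th1} hold for classical solutions of \eqref{LE} with any $q>2$ that is not an even integer.

\textbf{Failure of the \L ojasiewicz--Simon inequality.} On the smooth domain of Theorem \ref{th1} (a), each $U_\LL$ is a limit in $C^2(\overline\Omega)$ of solutions with different energies. Hence no inequality of the form $|\EE(U)-\EE(U_\LL)|^\beta\le C\|\EE'(U)\|$, with $\beta>0$, holds near $U_\LL$. Inequalities of this type, used for positive solutions in \cite{FS}, thus do not extend to solutions that change sign.

\textbf{Other domains.} The set in Theorem \ref{th1} (b) is disconnected and has finite regularity. We have not shown that an interval can occur on a connected set, or on a set of class $C^\infty$. The domain in Theorem \ref{th1} (a) is close to an annulus, or to a solid of revolution generated by one, and the discreteness of the spectrum on convex sets is not decided here.
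\end{remark}

\end{document}
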